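# All-Pairs Minimum Cut Values with Polylogarithmic Error under Differential Privacy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a polynomial-time $(\varepsilon,\delta)$-differentially private algorithm that releases the minimum cut values of all pairs of vertices in an arbitrary weighted $n$-vertex graph with additive error $O(\varepsilon^{-1}\log^3 n\,\log^3(n/\delta))$. The best previous bound was $\widetilde O(\sqrt n/\varepsilon)$, even for a single source, and the known lower bound is $\Omega(\log^{3/2}n)$. The optimal error is therefore polylogarithmic. This closes the exponential gap left open by Aamand, Chen, Dalirrooyfard, Mitrović, Silwal and Xu. The algorithm runs a separator-based binary tree mechanism on a Gomory–Hu tree that it never reveals.

## 1. Introduction

A graph $G$ assigns a nonnegative weight to each pair from a public set $V$ of $n$ vertices. Two graphs are *neighbors* if they differ on one pair, by at most 1. An algorithm $\mathcal A$ is $(\varepsilon,\delta)$-differentially private (DP) if
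$$\Pr[\mathcal A(G)\in O]\le e^{\varepsilon}\Pr[\mathcal A(G')\in O]+\delta$$
for all neighbors $G,G'$ and all events $O$. We want to release the minimum $a$–$b$ cut value $\lambda_G(a,b)$ for all pairs $a,b$.

### Previous results

- Releasing an actual approximately minimum $a$–$b$ cut requires error $\Omega(n)$, even for one pair (Dalirrooyfard, Mitrović and Nevmyvaka [6]).
- Aamand et al. [1] release cuts for all pairs with error $\widetilde O(n/\varepsilon)$, under pure DP. They asked whether the values alone can be released with polynomially smaller error.
- Aamand et al. [2] release the values with error $O(\sqrt{n\log(1/\delta)}\,\log n/\varepsilon)$. This is the best previous upper bound.
- The same paper shows that the expected maximum error must be $\Omega(\log^{3/2}n/\max\{\varepsilon,\delta\})$, even for a single source. This holds for $n^{-1+\Omega(1)}<\varepsilon<1$ and $\delta$ below a small constant.

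The authors of [2] pose two open problems: narrow this exponential gap, and beat $\widetilde O(\sqrt n)$ for a single source. The following theorem answers both.

### The new result

**Theorem 1.** Let $n\ge2$, $0<\varepsilon\le1$ and $0<\delta\le1/2$. There is an $(\varepsilon,\delta)$-DP algorithm, running in time $\mathrm{poly}(n,\log(1/\delta))$, that outputs numbers $\ell(a,b)$ such that with probability at least $1-\delta$,
$$\max_{a\ne b}|\ell(a,b)-\lambda_G(a,b)|=O\!\left(\frac{\log^3 n\,\log^3(n/\delta)}{\varepsilon}\right).$$

No bound on the weights is assumed. We use exact real arithmetic and sampling. We do not determine the optimal power of the logarithm, and we do not treat $\delta=0$.

The output can be compressed to a tree with the same error. Take a maximum spanning tree of $\ell$. The least weight on its $a$–$b$ path is at least $\ell(a,b)$. Also, some edge $uv$ of that path crosses a minimum $a$–$b$ cut, and so has $\lambda_G(u,v)\le\lambda_G(a,b)$.

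### Approach and credit

Dinitz, Fan, Liu, Upadhyay and Zou [7] generalized the binary tree mechanism [5, 9] to shortest-path distances. They split a public graph recursively by balanced separators, so that each private edge affects few pieces per level. They then join separators of adjacent levels by shortcuts.

We apply this idea to the Gomory–Hu tree, which always has one-vertex separators. The obstacle is that this tree depends on the private data, and by [6] we cannot publish which vertices lie in which piece. We therefore publish the separators and use the pieces only in the analysis. There are three stages.

1. We contract separators into a root, in polylogarithmically many batches. The vertices of a batch lie in different branches of the hidden tree.
2. We recursively split the hidden path from the root to each separator. Shortcut edges force each chosen vertex to lie exactly on that path. Each piece then chooses among all vertices, using a score that is unaffected by edges with no endpoint inside the piece.
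3. We undo the contractions. This stage reads the private graph without adding noise. We prove that, with high probability, it returns identical answers on neighboring graphs.

We also use the exponential mechanism [15], the disjointness of isolating cuts [4, 14], a tournament argument for random pivots [3], the privacy analysis of greedy set cover [13], and the principle of releasing stable quantities exactly [8]. Light edges that penalize large cuts appear in [1]. Truncated and order-statistic scores appear in [11].

## 2. Preliminaries

### Cuts and cut trees

Let $c_H(S)$ be the total weight leaving $S$ in a graph $H$. It satisfies
$$c(S)+c(S')\ge c(S\cap S')+c(S\cup S'),\qquad c(S)+c(S')\ge c(S\setminus S')+c(S'\setminus S).\tag{1}$$
For disjoint nonempty $A,B$, let $\lambda_H(A,B)=\min\{c_H(S):A\subseteq S,\ S\cap B=\emptyset\}$. We abbreviate $\lambda_H(\{x\},\{v,y\})$ to $\lambda_H(x,vy)$, and write $t^+=\max\{t,0\}$.

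The graph $H+t\cdot xy$ has weight $t\ge0$ added to the pair $xy$. This raises every $\lambda$-value by an amount in $[0,t]$. Hence it changes a difference of two such values by at most $t$.

A *cut tree* of $H$ is a tree $T$ on $V(H)$ in which deleting any edge $ab$ leaves the two sides of a minimum $a$–$b$ cut. Give each tree edge the value of its cut. Gomory and Hu [12] proved that cut trees exist, and that for all $a,b$, a lightest edge on the $a$–$b$ path gives a minimum $a$–$b$ cut.

**Lemma 2.** Let $xh$ be an edge of a cut tree, and let $L$ be its side containing $x$. If $x\in S$, then $c(S\cup L)\le c(S)$. If $x\notin S$, then $c(S\setminus L)\le c(S)$.

*Proof.* If $x\in S$, then $S\cap L$ is an $x$–$h$ cut, so $c(S\cap L)\ge c(L)$. Apply (1). For the second claim, complement $S$. ∎

Fix a cut tree $T$ and vertices $x\ne y$. Let $L_x$ be the $x$-side of the first edge of the $x$–$y$ path, and let $L_y$ be the $y$-side of its last edge. The *interior* of $(x,y)$ is
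$$Z=Z_T(x,y)=V(H)\setminus(L_x\cup L_y).$$
It consists of the vertices whose nearest point on the path is neither $x$ nor $y$. The *local graph* $\bar H$ is obtained by contracting $L_x$ into $x$ and $L_y$ into $y$.

**Lemma 3.** Let $F$ be a set of nonnegatively weighted edges inside $Z\cup\{x,y\}$.

(a) For disjoint nonempty $A,B\subseteq Z\cup\{x,y\}$, we have $\lambda_{H+F}(A,B)=\lambda_{\bar H+F}(A,B)$.

(b) Replacing the subtree $T[Z\cup\{x,y\}]$ by any cut tree of $\bar H+F$ gives a cut tree of $H+F$.

*Proof.* Given any cut, move $L_x$ to the side of $x$, and then $L_y$ to the side of $y$. By Lemma 2 its value in $H$ does not increase. Its restriction to $Z\cup\{x,y\}$ does not change. This proves (a).

In (b), the new tree edges give minimum cuts by (a). Every other tree edge keeps its cut. No edge of $F$ crosses that cut, so it remains minimum. ∎

### Parameters

Let $C_1$ be a large constant, and let $C_2$ be large in terms of $C_1$. Put
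$$\Lambda=\ln\frac n\delta,\quad \varepsilon_0=\frac{\varepsilon}{C_2\Lambda\ln n},\quad \Delta=\frac{C_1\Lambda}{\varepsilon_0},\quad W=100\Delta,\quad M=\lceil50C_1\Lambda\rceil,\quad D=\lfloor\log_2n\rfloor+1.$$
Thus $\Delta\ge1$ and $\varepsilon_0\le1/8$. To *select* an option means to sample it with probability proportional to $\exp(\varepsilon_0\cdot\text{score})$. *Noise* means a fresh Laplace variable of scale $1/\varepsilon_0$.

To break ties, the algorithm first adds an independent uniform weight from $[0,n^{-2}]$ to every pair. This changes each cut value by at most 1. We condition on these data-independent weights and regard them as part of the input.

For any two fixed inputs, the following then holds almost surely. In every graph obtained from either one by contractions and by adding rational multiples of $W$ to weights, distinct bipartitions have distinct values. Only Stage 3 uses this.

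### Conventions for the analysis

Fix neighbors $G_0$ and $G_1=G_0+\omega\cdot e$, where $0\le\omega\le1$. Let $G_s=G_0+s\omega\cdot e$ for $s\in[0,1]$. The algorithm runs on $G\in\{G_0,G_1\}$, and $G'$ denotes the other graph.

The *transcript* lists all selections and noisy values. The *loss* of a step is the logarithm of the ratio of its conditional probabilities (or densities) under $G$ and $G'$. With the transcript fixed, each graph $H$ that the algorithm builds from $G$ has a version $H_s$ built from $G_s$.

A transcript, or a prefix of one, is *good* if it satisfies the following conditions on input $G$.

- **(G1)** Every selected option has score within $\Delta$ of the best available score.
- **(G2)** Every noise in Stage 1, and every accumulated noise in Stage 2 (defined there), has absolute value at most $\Delta$.
- **(G3)** The counting condition stated in Section 3 holds.

## 3. Stage 1: choosing separators

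For nonempty $A\subseteq V$ and $t\ge0$, form $G[A,t]$ by contracting $A$ to a root $q$ and adding weight $t$ to every pair $qv$. A set $S\subseteq V\setminus A$ then has cut value $c_G(S)+t|S|$.

A *root cut* of $v$ is the $v$-side of a minimum $v$–$q$ cut. The graph is *$k$-small* if all root cuts of all vertices have size at most $k$. A *branch* of a cut tree $T$ is a component of $T-q$. Every branch is a root cut.

**Algorithm.** Start with $R=\{r\}$ for a fixed vertex $r$, with $\eta=0$ and $k=n$. While $k\ge1$, run the following *phase*. Put $\eta'=\eta+W/k$, and for $A\supseteq R$ and $v\notin A$ define
$$g_A(v)=\lambda_{G[A,\eta']}(v,q)-\lambda_{G[A,\eta]}(v,q).$$

1. Set $Q=\emptyset$. Repeatedly select either a vertex $v\notin R\cup Q$, with score $g_{R\cup Q}(v)$, or the symbol $\bot$, with score $3W/4$. Add each selected vertex to $Q$, and stop at $\bot$. Put $R'=R\cup Q$.
2. Repeat $M$ times:
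   - Let $X=\{v\in Q:\ g_{(R\cup Q)\setminus\{v\}}(v)+\text{noise}\ge0.7W\}$.
   - Remove $X$ from $Q$, and then record the *job* $(G[R\cup Q,\eta],X)$.
3. Abort if $Q\ne\emptyset$. Otherwise replace $(R,\eta,k)$ by $(R',\eta',4k/5)$.

There are $O(\log n)$ phases. Write $g^s$ for $g$ computed from $G_s$. Any two such versions differ by at most 1.

**Lemma 4.** The following hold for every input graph.

(a) Let $A\subseteq A'$ and $v\notin A'$. Every root cut of $v$ in $G[A',t]$ is contained in one in $G[A,t]$. Hence enlarging $A$ preserves $k$-smallness, and $g_{A'}(v)\le g_A(v)$.

(b) If $S$ and $S'$ are root cuts of $v$ in $G[A,\eta]$ and $G[A,\eta']$ respectively, then $W|S'|/k\le g_A(v)\le W|S|/k$.

(c) Let $B$ be a branch of a cut tree of $G[A,\eta]$. Let $A'\supseteq A$, $t\ge\eta$ and $v\in B\setminus A'$. If $S$ is a root cut of $v$ in $G[A',t]$, so is $S\cap B$.

(d) For $v\in Q$, let $S_v$ be an inclusion-minimal root cut of $v$ in $G[(R\cup Q)\setminus\{v\},t]$. The sets $S_v$ are pairwise disjoint.

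*Proof.* (a) Let $S,S'$ be root cuts for $A,A'$ respectively. Then $S\cup S'$ is feasible for $A$ and $S\cap S'$ is feasible for $A'$. By (1), both are optimal. The function $t\mapsto\lambda_{G[A,t]}(v,q)$ is piecewise linear, and away from breakpoints its slope is the size of any root cut. Integrating the slopes gives the claim about $g$.

(b) Evaluate the cut $S$ at $\eta'$ and the cut $S'$ at $\eta$.

(c) By Lemma 2, intersecting with $B$ does not increase $c_G(S)+\eta|S|$. It does not increase $(t-\eta)|S|$ either.

(d) The sets $S_v\setminus S_u$ and $S_u\setminus S_v$ are feasible for $v$ and $u$. By (1) they are optimal, and minimality gives disjointness. ∎

At the start of each phase, fix a cut tree of $G_0[R,\eta]$ and call its branches *cells*. Let $\pi_i(B)$ be the conditional probability that the $i$-th selection of the phase lies in cell $B$. The remaining goodness condition is:

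- **(G3)** In every phase and for every cell $B$, at most $M$ vertices of $B$ are selected, and $\sum_i\pi_i(B)\le4M$.

**Lemma 5.** As long as the transcript is good, the following hold for all $s\in[0,1]$.

(a) At the start of every phase, $G_s[R,\eta]$ is $k$-small. After the last phase, $R=V$.

(b) The algorithm does not abort.

(c) For every job $(H,X)$ and every cut tree of $H_s$, the vertices of $X$ lie in distinct branches.

*Proof.* (a) The claim is trivial initially. When $\bot$ is selected, every remaining vertex has $g^s_{R'}(v)\le3W/4+\Delta+1\le4W/5$. By Lemma 4(b), $G_s[R',\eta']$ is $(4k/5)$-small. Once $k<1$, no vertex can remain outside the root.

(b) In an iteration of step 2, consider a cell $B$ that meets $Q$. Let $v$ be the most recently selected vertex of $Q\cap B$. By Lemma 4(c), $g^0_A(v)$ depends on $A\supseteq R$ only through $A\cap B$. All other vertices of $Q\cap B$ were already in $Q$ when $v$ was selected. So Lemma 4(a) and (G1) give
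$$g^0_{(R\cup Q)\setminus\{v\}}(v)\ge3W/4-\Delta-1.$$
The noisy score of $v$ on input $G$ is thus at least $3W/4-2\Delta-2>0.7W$, and $v$ is removed. By (G3), $M$ iterations empty $Q$.

(c) Let $Q$ be the set just before $X$ is removed. Every $v\in X$ has $g^s_{(R\cup Q)\setminus\{v\}}(v)\ge0.7W-\Delta-1>W/2$. Take the disjoint sets $S_v$ of Lemma 4(d), for $G_s$ and $t=\eta$. By Lemma 4(b), $|S_v|>k/2$ for $v\in X$. By Lemma 4(c) and minimality, $S_v$ lies in the branch containing $v$. Since $H_s$ is $k$-small, no branch contains two such sets. ∎

**Lemma 6.** Given a good prefix up to the start of a phase, the probability that (G1) holds in that phase but (G3) fails is at most $n^2e^{26\varepsilon_0\Delta}2^{-M}+ne^{-M}$.

*Proof.* Fix a cell $B$, so $|B|\le k$. For each pair of distinct vertices in $B$, fix a minimum cut between them in $G_0[R,\eta]$. Say that $h$ *kills* $v$ if $h=v$, or if the $v$-side $U$ of their cut has $|U\cap B|\le k/2$. In every pair, at least one vertex kills the other.

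Suppose $h\in Q$ kills $v\notin Q$. Let $S\subseteq B$ be a root cut of $v$ in $G_0[R\cup Q,\eta]$. The set $S\cup U$ separates $v$ from $h$, so its value is at least that of $U$. By (1), $S\cap U$ is also a root cut. It has size at most $k/2$, so Lemma 4(b) gives
$$g_{R\cup Q}(v)\le W/2+1.\tag{2}$$

Call $v\in B$ *live* if no selected vertex kills it. Put
$$a_v=\exp\big(\varepsilon_0(g_{R\cup Q}(v)-3W/4)\big),\qquad \Phi=\sum_{v\text{ live}}a_v.$$
Initially $g\le W$, so $\Phi\le ne^{25\varepsilon_0\Delta}$. By Lemma 4(a), no $a_v$ ever increases. Conditioned on selecting a live vertex of $B$, the expected weight killed is
$$\frac1\Phi\sum_{h,v\text{ live}}a_ha_v\,\mathbf 1[h\text{ kills }v]\ \ge\ \frac\Phi2.$$
Hence $2^J\Phi$ is a nonnegative supermartingale, where $J$ counts the selections of live vertices of $B$.

Under (G1), every selected vertex has score at least $3W/4-\Delta$. So a selected vertex of $B$ is live, by (2), and $\Phi\ge e^{-\varepsilon_0\Delta}$ just before its selection. More than $M$ selections in $B$ therefore force $2^J\Phi$ to reach $2^Me^{-\varepsilon_0\Delta}$. By the maximal inequality, this has probability at most $ne^{26\varepsilon_0\Delta}2^{-M}$.

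Next, let $I_i$ indicate that the $i$-th selection lies in $B$. Its conditional distribution satisfies $\mathbb E[2^{-I_i}]=1-\pi_i(B)/2$. So $\prod_i2^{-I_i}e^{\pi_i(B)/2}$ is a supermartingale starting at 1. If $\sum_i I_i\le M$ and $\sum_i\pi_i(B)>4M$, it exceeds $e^M$, which has probability at most $e^{-M}$. A union bound over the cells finishes the proof. ∎

**Lemma 7.** On a good transcript, the loss of each phase is at most $22M\varepsilon_0$.

*Proof.* Let $U$ be the union of the at most two cells containing an endpoint of $e$. For $v\notin U$, Lemma 4(c) gives root cuts in the $G_0$-versions that $e$ does not cross. So the score of $v$ is the same under $G_0$ and $G_1$. Scores in $U$ differ by at most 1.

The loss of the $i$-th selection is therefore at most
$$\varepsilon_0\mathbf 1[\text{it lies in }U]+\ln\big(1+(e^{\varepsilon_0}-1)\pi_i(U)\big)\le\varepsilon_0\mathbf 1[\text{it lies in }U]+2\varepsilon_0\pi_i(U).$$
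By (G3), these losses sum to at most $18M\varepsilon_0$.

In an iteration of step 2, apply Lemma 4(d) to $G_0$. For each $t\in\{\eta,\eta'\}$, the edge $e$ crosses at most two of the sets $S_v$. So the vector of scores changes by at most 4 in $\ell_1$, and the iteration has loss at most $4\varepsilon_0$. ∎

## 4. Stage 2: a binary tree mechanism on hidden paths

### A local score for splitting a path

For distinct vertices $x,v,y$ of a graph $K$, define the *betweenness*
$$\beta_K(x,v,y)=\lambda_K(v,xy)-\max\{\lambda_K(x,vy),\lambda_K(y,vx)\}.$$
For any cut tree $T$ of $K$, it has three properties.

- **(B1)** $\beta_{K+t\cdot xy}(x,v,y)=\beta_K(x,v,y)-t$.
- **(B2)** If $v\notin Z_T(x,y)$, then $\beta_K(x,v,y)\le0$. Indeed, suppose $v\in L_x$. The tree's minimum $v$–$x$ cut keeps $y$ with $x$, so $\lambda(v,xy)=\lambda(v,x)\le\lambda(x,vy)$. The case $v\in L_y$ is symmetric.
- **(B3)** If the $v$–$x$ path and the $v$–$y$ path each have a lightest edge that lies on the $x$–$y$ path, then $\beta_K(x,v,y)\ge0$. Indeed, $\lambda(x,vy)=\lambda(x,v)\le\lambda(v,xy)$, and likewise for $y$.

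Let $\beta_K^{(N)}(x,y)$ be the $(N+1)$-st largest of the numbers $\beta_K(x,v,y)^+$ over $v\notin\{x,y\}$, or 0 if there are at most $N$ such vertices. Thus $\beta_K^{(N)}(x,y)<W$ says that at most $N$ vertices have betweenness at least $W$.

Also define
$$m_K(x,z,y)=\min_{v\ne z}\big[\lambda_K(z,\{v,x,y\})-\lambda_K(z,v)\big]\ \ge0.$$

- **(B4)** If $m_K(x,z,y)>0$, then $z$ lies on the $x$–$y$ path of every cut tree $T$ of $K$. Otherwise $x$ and $y$ lie in one component of $T-z$, and the neighbor $v$ of $z$ in that component makes the bracket zero.

Let $N_d=\lfloor n/2^d\rfloor$, so $N_0=n$ and $N_D=0$. For $z\notin\{x,y\}$, let
$$K^z=K+W\cdot xz+W\cdot zy.$$
We call the two added edges *shortcuts*. The score of $z$ at level $d$ is
$$\Psi_d(K;x,z,y)=\Big(\min\big\{\beta_K(x,z,y),\ m_{K^z}(x,z,y),\ W-\beta^{(N_d)}_{K^z}(x,z),\ W-\beta^{(N_d)}_{K^z}(z,y)\big\}\Big)^+.$$
Changing one weight of $K$ by $t$ changes the score by at most $|t|$.

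**Lemma 8 (a good split exists).** If $\beta_K^{(N_{d-1})}(x,y)<W<\beta_K^{(0)}(x,y)$, then $\Psi_d(K;x,z,y)=W$ for some $z$.

*Proof.* Let $T$ be a cut tree of $K'=K+W\cdot xy$, and let $U=\{v:\beta_{K'}(x,v,y)\ge0\}$. By (B1), $|U|\le N_{d-1}$, and some vertex has positive betweenness in $K'$. By (B2), the $x$–$y$ path has an internal vertex.

Let $z$ be the last internal vertex with $|U\cap Z_T(x,z)|\le N_{d-1}/2$. Such a vertex exists because the first internal vertex gives an empty interior. We claim that also $|U\cap Z_T(z,y)|\le N_{d-1}/2$. Let $z'$ be the next vertex on the path. If $z'=y$, then $Z_T(z,y)$ is empty. Otherwise $Z_T(x,z')$ contains more than $N_{d-1}/2$ vertices of $U$ and is disjoint from $Z_T(z,y)$. Both counts are thus at most $N_d$.

By (B3) and (B1), $\beta_K(x,z,y)\ge W$.

A cut that separates $z$ from both $x$ and $y$ costs $2W$ more in $K^z$ than in $K'$. Every other cut has the same value in both graphs. No cut of $T$ is of the first kind. So $T$ is also a cut tree of $K^z$, with the same values, and $m_{K^z}(x,z,y)\ge2W$.

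Finally, suppose $\beta_{K^z}(x,v,z)>0$. By (B2), $v\in Z_T(x,z)$. Every tree edge between $v$ and the $x$–$y$ path has value at least
$$\lambda_{K^z}(v,xz)>\max\{\lambda_{K^z}(v,x),\lambda_{K^z}(v,z)\}.$$
So no such edge is lightest on the $v$–$x$ path or on the $v$–$z$ path. The $v$–$y$ path contains the $v$–$z$ path, so none is lightest there either. By (B3), $v\in U$. Hence $\beta^{(N_d)}_{K^z}(x,z)=0$, and symmetrically $\beta^{(N_d)}_{K^z}(z,y)=0$. ∎

**Lemma 9 (the score is local).** Let $Z$ and $\bar H$ be the interior and local graph of $(x,y)$ in a cut tree of $H$. For $t\ge0$, put $K=H+t\cdot xy$ and $\bar K=\bar H+t\cdot xy$. Then
$$\Psi_d(K;x,z,y)=\begin{cases}\Psi_d(\bar K;x,z,y)&\text{if }z\in Z,\\0&\text{if }z\notin Z.\end{cases}$$

*Proof.* If $z\notin Z$, then $\beta_K(x,z,y)\le0$ by (B1) and (B2).

Let $z\in Z$. By Lemma 3(a), all $\lambda$-values whose arguments lie in $Z\cup\{x,y\}$ agree in the two computations. It remains to show that the other vertices $v$ do not matter.

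First consider $m$. Let $v\in L_x$. Some minimum $z$–$x$ cut in $K^z$ keeps $L_x$ together, so $\lambda(z,v)\le\lambda(z,x)$. Also $\lambda(z,\{v,x,y\})\ge\lambda(z,xy)$. So the bracket for $v$ is at least the bracket for $x$. The same argument applies to $L_y$. Hence $m$ agrees in the two computations. If it is zero, both scores are zero.

If $m>0$, then $z$ lies on the $x$–$y$ path of a cut tree of $\bar K^z$. Lemma 3(b) extends this to a cut tree of $K^z$ in which the interiors of $(x,z)$ and $(z,y)$ lie inside $Z$. By (B2), vertices outside $Z$ contribute only zeros to the two order statistics. ∎

### The algorithm

Each job $(H,X)$ is processed separately, on its own copy of $H$. For each $p\in X$ we keep a sequence of vertices from $q$ to $p$. Two consecutive entries form a *gap* $\gamma=(x,y)$, with $x$ the earlier entry. Each gap is open or closed, and has an estimate $\hat c_\gamma$.

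Initially the sequences are $(q,p)$, all gaps are open, and $\hat c_{(q,p)}=\lambda_H(q,p)+\text{noise}$. For levels $d=1,\dots,D$:

1. For every open gap $\gamma=(x,y)$, let
$$K_\gamma=H+\big(\hat c_\gamma+2\Delta-\lambda_H(x,y)\big)^+\cdot xy.$$
Select either a vertex $z\notin\{x,y\}$, with score $\Psi_d(K_\gamma;x,z,y)$, or $\bot$, with score $W/2$. If $\bot$ is selected, close the gap.
2. For every gap $\gamma$ that selected a vertex $z$, insert $z$ between $x$ and $y$. The two new gaps are open, with estimates
$$\hat c_{(x,z)}=\hat c_\gamma+W+\lambda_H(x,zy)-\lambda_H(x,y)+\text{noise},$$
$$\hat c_{(z,y)}=\hat c_\gamma+W+\lambda_H(y,zx)-\lambda_H(x,y)+\text{noise}.$$
3. For all these gaps, add the shortcuts $W\cdot xz$ and $W\cdot zy$ to $H$.

The initialization is one *round*. So is each execution of step 1 or step 2, over all gaps together. A job thus has $2D+1$ rounds. The *accumulated noise* of a gap is the sum of the at most $D+1$ noises used for it and its ancestors.

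Call a cut tree *compatible* if the vertices of $X$ lie in distinct branches and each sequence appears, in order, on its $q$–$p$ path. In a compatible tree:

- The interiors of the gaps are pairwise disjoint, and the subtrees $T[Z\cup\{x,y\}]$ are edge-disjoint.
- For a gap in the sequence of $p$, we have $p\in L_y$ and $(X\setminus\{p\})\cup\{q\}\subseteq L_x$.
- The subtree of any other gap lies entirely in $L_x$ or entirely in $L_y$.

**Lemma 10.** If the transcript is good through level $d$, then for every $s\in[0,1]$ the current graph $H_s$ satisfies the following.

(a) It has a compatible cut tree.

(b) Every gap has $|\hat c_\gamma-\lambda_{H_s}(x,y)|\le2\Delta$.

(c) Open gaps have $\beta^{(N_d)}_{H_s}(x,y)<W$, and closed gaps have $\beta^{(0)}_{H_s}(x,y)\le W$.

(d) Each pairwise minimum cut value has increased by at most $2dW$ since the job began.

*Proof.* We use induction on $d$. For (b), we show that on the actual input, $\hat c_\gamma-\lambda_H(x,y)$ equals the accumulated noise. This suffices because $\Delta+1\le2\Delta$. The case $d=0$ follows from Lemma 5(c).

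Consider step 1 of level $d$. The weight added to form $K_\gamma$ is at most $4\Delta$. So the score used for $z$ is within $4\Delta+1\le5\Delta$ of $\Psi_d(H_s;x,z,y)$.

If $\bot$ is selected, (G1) gives $\Psi_d(H_s;x,z,y)\le W/2+6\Delta<W$ for all $z$. Lemma 8 then gives $\beta^{(0)}_{H_s}(x,y)\le W$. If a vertex $z$ is selected, (G1) gives
$$\Psi_d(H_s;x,z,y)\ge W/2-6\Delta>0.\tag{3}$$

Take a compatible cut tree of $H_s$, and add the shortcuts one gap at a time. By (3) and Lemma 9, $z$ lies in the interior of its gap and has positive score in the local graph. By (B4), it lies on the $x$–$y$ path of a cut tree of $\bar H_s^{\,z}$. Substituting this tree as in Lemma 3(b) gives a cut tree compatible with the refined sequences.

The two new gaps satisfy (c), because the score is positive. Since $z$ is now on the path,
$$\lambda_{H_s^z}(x,z)=\lambda_{H_s^z}(x,zy)=\lambda_{H_s}(x,zy)+W,$$
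and likewise for $(z,y)$. This gives the claim about accumulated noise.

The substitution leaves the interior and local graph of every other gap unchanged. By Lemma 3(a), (B2) and Lemma 9, the cut values, positive betweenness values and scores used for those gaps are also unchanged. So the argument applies to all gaps in turn. This proves (a)–(c).

For (d), use the compatible tree from the start of the level. The shortcuts of a gap can cross only the cuts of edges in that gap's subtree. So each tree cut gains at most $2W$. ∎

**Lemma 11.** After a good prefix, every possible outcome of the next round has loss at most $8\varepsilon_0$ in absolute value.

*Proof.* For a fixed tree $T$, the set of $s$ for which $T$ is a cut tree of $H_s$ is defined by non-strict linear inequalities. It is therefore a closed interval or empty. There are finitely many trees. So by Lemma 10(a), we can divide $[0,1]$ into finitely many closed intervals, each with one compatible cut tree valid throughout. Fix such an interval, of length $\rho$.

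In the initial round, $\lambda_{H_s}(q,p)$ is constant on the interval unless the branch of $p$ contains an endpoint of $e$. So these values change by at most $2\rho$ in $\ell_1$.

For the other rounds, consider a gap whose interior contains neither endpoint of $e$. In its local graph, $e$ is either a loop or the edge $xy$. In both cases, the weight of $xy$ and the value $\lambda_{H_s}(x,y)$ change at the same rate. Hence the graph
$$\bar H_s+\big(\hat c_\gamma+2\Delta-\lambda_{H_s}(x,y)\big)\cdot xy$$
does not depend on $s$. The coefficient here is nonnegative by Lemma 10(b). By Lemma 9, all scores of this gap are constant on the interval.

The two differences of cut values in step 2 are also constant. By (3), $z$ is in the interior, so they can be computed in the local graph, and every cut involved separates $x$ from $y$.

At most two gaps have an endpoint of $e$ in their interior. For such a gap, every score changes by at most $2\rho$, because two weights of $K_\gamma$ each change by at most $\rho$. Each of its two differences changes by at most $\rho$.

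Now sum over the intervals. In a selection round,
$$\sum_\gamma\max_z\big|\text{score under }G_0-\text{score under }G_1\big|\le4.$$
Accounting for the normalizing constants, the absolute loss is at most $8\varepsilon_0$. In a noise round, the values change by at most 4 in $\ell_1$, so the absolute loss is at most $4\varepsilon_0$. ∎

## 5. Stage 3: undoing the contractions

For $H=G[A,t]$, regard $\lambda_H$ as a function on pairs from $V$. Vertices of $A$ are identified with $q$, and the value is $\infty$ when both vertices lie in $A$. A table $\ell$ is *$\alpha$-valid for $H$* if
$$\lambda_H-\alpha\le\ell\le\lambda_H.$$

For a job $(H,X)$, let $H$ now denote its initial graph and $H^*$ its graph after all shortcuts. Let $H/X$ be $H$ with $X$ contracted into the root. For each final gap $\gamma=(x,y)$, let $C_\gamma$ be the $x$-side of the minimum $x$–$y$ cut in $H^*$. This cut is unique by tie-breaking. So in every cut tree it is given by an edge of the $x$–$y$ path.

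To *lift* a table $\ell$ through the job, compute
$$u(a,b)=\min\Big(\{\ell(a,b)\}\cup\{\hat c_\gamma+2W:\ C_\gamma\text{ separates }a\text{ and }b\}\Big)$$
and return $u-(2D+3)W$.

**Algorithm.** Start with $\ell\equiv\infty$ and go through the phases from last to first. In each phase, subtract $W$ from the table, and then lift it through the phase's jobs in the order they were recorded. Output the final table.

The analysis uses one uncrossing lemma.

**Lemma 12.** Suppose that:

- $S$ and $C$ contain $x$ but not $y$, and both have cut value at most $\tau$;
- $v$ lies in exactly one of $S$ and $C$, and $\beta(x,v,y)\le W$;
- $S$ separates $v$ from a vertex $v'$;
- $Y$ contains $v$, avoids $x$ and $y$, and has $c(Y)\le\lambda(v,xy)+\sigma$.

Then some subset of $Y$ separates $v$ from $v'$ and has cut value at most $\tau+W+\sigma$.

*Proof.* Put $\mu=\max\{\lambda(x,vy),\lambda(y,vx)\}$. One of $S,C$ contains $v$ and the other does not, so $\mu\le\tau$. Also $c(Y)\le\mu+W+\sigma$. If $v'\notin Y$, take $Y$ itself.

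Otherwise, both $Y\setminus S$ and $Y\cap S$ separate $v$ from $v'$. We have $c(S\setminus Y)\ge\lambda(x,vy)$ and $c(S\cup Y)\ge\lambda(y,vx)$. By (1),
$$\min\{c(Y\setminus S),c(Y\cap S)\}\le c(S)+c(Y)-\mu\le\tau+W+\sigma.\qquad∎$$

**Lemma 13.** Fix a good transcript and a job. Suppose $\ell$ is $\alpha$-valid for both $H_0/X$ and $H_1/X$. Then lifting $\ell$ gives the same table under $G_0$ and $G_1$. This table is $(\alpha+(2D+3)W)$-valid for both $H_0$ and $H_1$.

*Proof.* Since $N_D=0$, Lemma 10(c) shows that every final gap has $\beta(x,v,y)\le W$ for all $v$, in both $H^*_0$ and $H^*_1$. Validity of $\ell$ gives the following in both graphs:

$(\ast)$ Every set that avoids $X\cup\{q\}$ and separates $a$ from $b$ has cut value at least $\ell(a,b)$.

*Validity.* Fix either input. Pairs inside the root keep the value $\infty$, so consider any other pair $a,b$. Every term in the minimum defining $u(a,b)$ is at least $\lambda_H(a,b)-\alpha$, by validity of $\ell$ and Lemma 10(b). This gives the required lower bound.

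For the upper bound, put $\tau=\lambda_{H^*}(a,b)$. By Lemma 10(d), it suffices to show $u(a,b)\le\tau+3W$. We may assume $\ell(a,b)>\tau+W$.

In a compatible cut tree of $H^*$, take an edge giving a minimum $a$–$b$ cut. By $(\ast)$, this cut separates $q$ from some $p\in X$. So the edge lies on the path of some gap $\gamma=(x,y)$. Let $S$ be its $x$-side. Then $c(C_\gamma)\le c(S)=\tau$.

Suppose $C_\gamma$ does not separate $a$ from $b$. Then one of them, say $v$, lies in exactly one of $S$ and $C_\gamma$. Both cuts come from edges of the gap's path, so $v$ lies in its interior $Z$. By Lemma 3(a), there is a minimum $v$–$\{x,y\}$ cut with $v$-side $Y\subseteq Z$. Lemma 12 gives a subset of $Z$ that separates $a$ from $b$ and has value at most $\tau+W$. This contradicts $(\ast)$.

Hence $C_\gamma$ separates the pair, and $u(a,b)\le\hat c_\gamma+2W\le\tau+3W$.

*Equality of the tables.* A gap $\gamma=(x,y)$ can affect $u(a,b)$ only if $\hat c_\gamma+2W<\ell(a,b)$. Assume this, and let $C^0,C^1$ be its minimum cuts under the two inputs. We show that either both separate $a$ from $b$ or neither does.

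Suppose exactly one does. Then some $v\in\{a,b\}$ lies in exactly one of $C^0,C^1$. For $i=0,1$, take a compatible cut tree of $H_i^*$, with sets $L^i_x,L^i_y$. Then $C^i$ contains $L^i_x$ and avoids $L_y^i$. Let $Y_i$ be the $v$-side of a minimum $v$–$\{x,y\}$ cut in $H_i^*$, chosen using Lemma 2 as follows:

- If $v\in C^i$, then $v\notin L^i_y$, and we choose $Y_i$ to avoid $L^i_y$.
- If $v\notin C^i$, then $v\notin L^i_x$, and we choose $Y_i$ to avoid $L^i_x$.

Each case occurs for one value of $i$. In both trees, $L_y$ contains the last vertex $p$ of the gap's sequence, and $L_x$ contains the rest of $X\cup\{q\}$. Therefore $Y=Y_0\cap Y_1$ avoids $X\cup\{q\}$.

Now work in $H_0^*$. Optimality of $Y_0$ gives $c(Y_0\cup Y_1)\ge c(Y_0)$. So by (1),
$$c(Y)\le c(Y_1)\le\lambda_{H_1^*}(v,xy)\le\lambda_{H_0^*}(v,xy)+1.$$
By Lemma 10(b), both $C^0$ and $C^1$ have value at most $\hat c_\gamma+2\Delta$ in $H_0^*$. Lemma 12 gives a subset of $Y$ that separates $a$ from $b$ and has value at most
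$$\hat c_\gamma+2\Delta+W+1<\ell(a,b).$$
This contradicts $(\ast)$. ∎

**Lemma 14.** On a good transcript, Stage 3 outputs the same table under $G_0$ and $G_1$. This table is $O(MDW\log n)$-valid for both graphs.

*Proof.* By Lemma 5(a), the final root set is $V$, so the initial table is $0$-valid.

Suppose the table is $\alpha$-valid for the graphs $G_i[R',\eta']$, $i=0,1$, that end some phase. The graph $G_i[R',\eta]$ is $k$-small. So each pair not inside the root has a minimum cut whose non-root side lies in one branch and has at most $k$ vertices. Hence
$$\lambda_{G_i[R',\eta]}\le\lambda_{G_i[R',\eta']}\le\lambda_{G_i[R',\eta]}+W.$$
After subtracting $W$, the table is $(\alpha+W)$-valid for $G_i[R',\eta]$.

This graph is $H_i/X$ for the first job of the phase. The graph $H_i$ of each job is $H_i/X$ for the next job, and the last job has $H_i=G_i[R,\eta]$. So Lemma 13 applies to the jobs in turn.

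After all phases we reach $G_i[\{r\},0]=G_i$. Each of the $O(\log n)$ phases adds $W+M(2D+3)W$ to the error. ∎

## 6. Proof of Theorem 1

**The transcript is good with probability at least $1-\delta/2$.** A selection violates (G1) with probability at most $ne^{-\varepsilon_0\Delta}$.

Index the Stage 2 noises in advance by the job, the vertex $p$, and the position in the binary tree of gaps. A noise $\xi$ satisfies $\mathbb E e^{\pm\varepsilon_0\xi/2}=4/3$. So a fixed sum of at most $D+1$ noises violates (G2) with probability at most $2(4/3)^{D+1}e^{-\varepsilon_0\Delta/2}$.

Since $2^D\le2n$, there are at most $Mn^{O(1)}$ selections and sums. Lemma 6 handles (G3). We have $\varepsilon_0\Delta=C_1\Lambda$ and $M=\lceil50C_1\Lambda\rceil$. The total failure probability is therefore at most $Mn^{O(1)}e^{-C_1\Lambda/2}$, which is at most $\delta/2$ for large $C_1$.

**Accuracy.** Take $G_0=G_1=G$. By Lemma 14, on a good transcript the error, including tie-breaking, is
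$$O(MDW\log n)+1=O\!\left(\Lambda\cdot\log n\cdot\frac{\Lambda^2\log n}{\varepsilon}\cdot\log n\right)=O\!\left(\frac{\Lambda^3\log^3n}{\varepsilon}\right).$$

**Privacy.** By Lemma 7, the loss of Stage 1 on a good transcript is $O(\varepsilon_0\Lambda\log n)$.

Stage 2 has $N=O(\Lambda\log^2n)$ rounds in total. Let $\mathcal L_j$ be the loss of round $j$ if the preceding prefix is good, and 0 otherwise. By Lemma 11, $|\mathcal L_j|\le8\varepsilon_0$. A log-likelihood ratio bounded in absolute value by $\rho$ has expectation at most $\rho(e^\rho-1)$ [10]. So the conditional expectation of $\mathcal L_j$ is at most $128\varepsilon_0^2$.

By the Azuma–Hoeffding inequality, with probability at least $1-\delta/2$,
$$\sum_j\mathcal L_j\le128N\varepsilon_0^2+8\varepsilon_0\sqrt{2N\ln(2/\delta)}=O\big(\varepsilon_0^2\Lambda\log^2n+\varepsilon_0\Lambda\log n\big).$$
For large $C_2$, the bounds for the two stages sum to at most $\varepsilon$.

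Let $\mathcal T$ be the set of good transcripts with total loss at most $\varepsilon$. We have shown that $\Pr_G[\mathcal T]\ge1-\delta$. By Lemma 14, each transcript in $\mathcal T$ produces the same output under $G$ and $G'$. So for every event $O$,
$$\Pr_G[\text{output}\in O]\le\delta+\Pr_G[\mathcal T,\ \text{output}\in O]\le\delta+e^{\varepsilon}\Pr_{G'}[\text{output}\in O].$$
The argument allowed $G$ to be either of the two neighbors. Averaging over the tie-breaking weights proves $(\varepsilon,\delta)$-DP.

**Running time.** There are at most $Mn^{O(1)}$ selections and gaps. Every score, estimate and cut $C_\gamma$ requires polynomially many minimum cut computations. ∎

**Remark.** The same bound holds for the expected maximum error, which is the measure used in the lower bound of [2]. Run the algorithm with parameters $\varepsilon/2$ and $\min\{\delta,n^{-4}\}$. Separately release each of the $\binom n2$ values with Laplace noise of scale $n^2/\varepsilon$, which is $(\varepsilon/2)$-DP. Clip each output (taken as 0 after an abort) to within $n^4/\varepsilon$ of this crude estimate. The failure events then contribute only $O(1/\varepsilon)$ to the expectation.
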